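\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BC}{\mathbb C}
\newcommand{\mH}{\mathcal H}
\newcommand{\mC}{\mathcal C}
\newcommand{\mU}{\mathcal U}
\newcommand{\Ofr}{\Omega^{\mathrm{fr}}}

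\begin{document}

\title{Approximating cell-like maps in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cell-like self-maps of a closed manifold of dimension at least ten cannot be approximated by homeomorphisms in a way that depends continuously on the map. The same holds for compact Hilbert cube manifolds. More strongly, there is a compact set of uniform limits of homeomorphisms that has no continuous family of approximate inverses. For the proof we build classes in $\pi_{4r+2}\Homeo(S^1\times D^{n-1}\fix\partial)$ out of cyclic chains of homeomorphisms, detect them by framed cobordism, and move all of them into a single equicontinuous set.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper studies the approximation of cell-like maps by homeomorphisms when the maps vary in a family. Let $M$ be a compact manifold or a compact Hilbert cube manifold. Choose a metric $d$ on $M$ and give spaces of maps the supremum metric. Write $H(M)$ for the homeomorphism group and $\bar H(M)$ for its closure in the space of all self-maps. A \emph{near-homeomorphism} is an element of $\bar H(M)$. A map is \emph{cell-like} if each of its point inverses has the shape of a point. For closed $M$, the cell-like approximation theorem identifies the cell-like self-maps with the near-homeomorphisms. It is due to Siebenmann \cite{Si} in dimensions at least five and to Quinn \cite{Qu} in dimension four, and Chapman \cite{Ch} proved it for Hilbert cube manifolds. See \cite{La} for a survey.

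We say that $C\subset \bar H(M)$ is \emph{continuously approximable} if for every $\epsilon>0$ there is a continuous $h:C\to H(M)$ with $d(h(f),f)<\epsilon$ for all $f\in C$. The space $\bar H(M)$ was studied by Haver \cite{Ha}. Whether it is continuously approximable is an old problem of infinite-dimensional topology; see the sections on spaces of homeomorphisms in the problem lists \cite{Ge} and \cite{We}. A positive answer would be a canonical form of the cell-like approximation theorem.

Every finite-dimensional compact subset of $\bar H(M)$ is continuously approximable. One chooses homeomorphisms at the vertices of a fine nerve and extends over one skeleton at a time, using the local contractibility of $H(M)$ (for manifolds, \cite{Cv} and \cite{EK}). Accuracy is lost at each skeleton, so this argument needs a bound on the dimension. For Hilbert cube manifolds Ferry \cite{Fe} constructed approximations that need no such bound, but his construction starts from a map together with a controlled homotopy inverse.

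Our main result is that $\bar H(M)$ is not continuously approximable if $M$ has dimension at least ten or is a Hilbert cube manifold. It is already the choice of an inverse that fails. Define an \emph{$\epsilon$-inverse} for $C\subset\bar H(M)$ to be a continuous map $g:C\times M\to M$ with
$$d\big(f(g(f,x)),x\big)<\epsilon\qquad\text{for all } f\in C,\ x\in M.$$
We construct a compact $C\subset \bar H(M)$ which has no $\epsilon$-inverse once $\epsilon$ is small. See Theorem \ref{main} and Corollary \ref{no approximation}. We do not settle the problem in dimensions below ten.

The construction takes place in $S^1\times D^{n-1}$. A \emph{bead} is a family of homeomorphisms that sweeps one thickened Moore space over a neighboring one. Stringing $r+1$ beads around the circle gives a $(4r+2)$-sphere of homeomorphisms, which we call a \emph{necklace}. Its action on pairs of points records the element $\alpha_{r+1}$ of order three in the stable homotopy groups of spheres. By letting the beads change size, and always applying large beads before small ones, we put the necklaces for all $r$ into one compact set of near-homeomorphisms. A continuous function on that set is nearly independent of all but a bounded number of beads, and so it cannot record $\alpha_{r+1}$ for large $r$. An $\epsilon$-inverse would give a function that does.

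The non-nilpotence of the Adams map \cite{Ad} was used by Taylor \cite{Ta} to construct a cell-like map that is not a shape equivalence. The domain of his map is infinite-dimensional, whereas each map in our family is a limit of homeomorphisms of a fixed finite-dimensional manifold. We obtain beads from families of embeddings by isotopy extension, as Budney and Gabai obtain the barbell map \cite[\S5]{BG}. Our invariant is a framed version of their count of cocircular pairs \cite[\S2]{BG}; see also Dax \cite{Da}. Linked pieces that carry independent parameters occur in Watanabe's graph surgery \cite{Wa}, and the cyclic product defining a necklace has the pattern of Loday's symbols \cite{Lo}.

In \S\ref{beads} we construct beads and in \S\ref{necklaces} we assemble them into necklaces. In \S\ref{invariant} we define the invariant and compute it on a necklace. In \S\ref{sorting} we construct the compact family. The main theorem is proved in \S\ref{inverses}. Two further consequences appear in \S\ref{applications} and some questions in \S\ref{questions}.

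\section{Beads}\label{beads}

In this section we realize self-maps of a Moore space by families of homeomorphisms. Throughout the paper $n\ge 10$.

\begin{notation}
Let $e$ be the first basis vector of $\BR^n=\BR\times\BR^{n-1}$ and $\theta$ the first coordinate. Supports are closed. In a product of homeomorphisms the rightmost factor acts first. Let $P=S^2\cup_3 e^3$, let $\iota:S^2\to P$ be the inclusion, and let $\pi:P\to S^3$ be the collapse.
\end{notation}

We use the following theorem. Adams constructed the map after sufficiently many suspensions, and Cohen and Neisendorfer desuspended it to $P$.

\begin{theorem}[\cite{Ad}, \cite{CN}]\label{adams}
There is a based map $v:\Sigma^4P\to P$ that induces an isomorphism in complex $K$-theory.
\end{theorem}

Write $v^k:\Sigma^{4k}P\to P$ for the iterates of $v$, and define
$$\alpha_k=\pi\circ v^k\circ\Sigma^{4k}\iota\in\pi^s_{4k-1},\qquad v_0=v\circ\Sigma^4\iota\circ\Sigma^3\pi:\Sigma^3P\to P.$$

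\begin{lemma}[Adams]\label{alpha}
For $k\ge1$ the element $\alpha_k$ has order three.
\end{lemma}

\begin{proof}
Since $3\iota=0$ we have $3\alpha_k=0$. If $\alpha_k=0$, then stably $v^k\iota=\iota\beta$ for some $\beta\in\pi^s_{4k}$. The element $\beta$ has finite order, so it induces zero on reduced $K$-homology. But $\iota$ maps onto $\tilde K_0(P)=\BZ/3$ and $v^k$ induces an isomorphism, so $v^k\iota$ does not induce zero.
\end{proof}

\begin{construction}\label{domain}
The map $z\mapsto(z^3,(1-|z|)z)$ from the unit disc to $\BC^2$ embeds $S^1\cup_3e^2$ in $\BR^4$. Its suspension therefore embeds in $\BR^5$. Let $Q$ be a compact smooth regular neighborhood of the suspension, so that $Q\simeq P$.

Write $\BR^n=\BR^5\times\BR^5\times\BR^{n-10}$. In the first factor, place a small copy of $Q$ in the slab $1<\theta<4/3$ with a leftmost point on the $\theta$-axis. Join it to the half-space $\theta\le1/2$ by a thin tube about the axis, called the \emph{neck}. Let $\hat Q\subset\BR^5$ be the union of the half-space, the neck and $Q$. For a small $\delta>0$ define subsets of $\BR^n$ by
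$$L=\{\theta\le 1/2\},\qquad A=L\cup(\hat Q\times D^{n-5}_\delta),$$
with corners rounded. Then $(A,L)\simeq(P,*)$, and the closure of $A\setminus L$ is a compact subset of $[1/2,4/3)\times\inte D^{n-1}$. In particular $A-e\subset\inte L$. Put
$$U=\inte A\cap\big((0,4/3)\times\inte D^{n-1}\big).$$
\end{construction}

\begin{definition}\label{bead}
Let $F:\Sigma^qP\to P$ be a based map, $q\ge1$. A \emph{bead for $F$} is a continuous family $\psi(y)$, $y\in D^q$, of homeomorphisms of $\BR^n$ such that

a) all the $\psi(y)$ are supported in one compact subset of $U$,

b) if $y\in\partial D^q$, then $\psi(y)$ is the identity on $A-e$,

c) the map $(D^q/\partial D^q)\wedge\big((A-e)/(L-e)\big)\to A/L$ induced by $(y,x)\mapsto\psi(y)(x)$ is homotopic to $F$.
\end{definition}

The map in c) is defined because $\psi(y)$ preserves $A$ and fixes $L-e$, and because of b).

\begin{proposition}\label{beads exist}
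Every $F:\Sigma^qP\to P$ has a bead, which can be taken to consist of diffeomorphisms.
\end{proposition}

\begin{proof}
We first construct the restrictions to $A-e$. Write points of $\BR^5\times\BR^5\times\BR^{n-10}$ as $(w,x,u)$. The part of $A-e$ in $\theta>0$ is a piece of thickened neck ending in a thickened copy of $Q$. Shrink these, push them along the $\theta$-axis to the point $a$ of the first factor with $\theta(a)=2/5$, and bend the neck through a right angle so that $Q$ becomes parallel to the second factor. This is an isotopy of $A-e$ with compact support in $U\cap\inte L$. We can arrange that at its end, the part of the image of $A-e$ in the quadrant $\{\theta\ge1/3,\ x_1\ge b\}$ is
$$X=\{(w,x,u): x\in Q',\ |(w-a,u)|\le\epsilon\}.$$
Here $b>0$ is small, and $Q'\subset\{x_1\ge b,\ |x|<\delta/2\}$ is a copy of $Q$ together with a stub of neck that ends on $x_1=b$. Keeping $Q'$ fixed, we can make $\epsilon$ as small as we like.

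Represent $F$ by a smooth map $\phi:D^q\times Q'\to\inte\hat Q$ with image in $\theta\ge2/5$ and near the $\theta$-axis. Take $\phi$ equal to $a$ near $\partial D^q\times Q'$ and near $x_1=b$. If $\epsilon$ is small, then for every $y$ the shear
$$(w,x,u)\longmapsto(w+\phi(y,x)-a,\ x,\ u)$$
embeds $X$ in the intersection of $U$ with the quadrant. It is the identity near $x_1=b$, so it extends by the identity over the rest of the image of $A-e$. It is also the identity for $y$ near $\partial D^q$. Attach a collar to $D^q$ and undo the preliminary isotopy along it. We obtain a family of smooth embeddings of $A-e$, parametrized by a $q$-disc, which equals the inclusion over the boundary and induces $F$.

All the motion takes place in a compact subset of $U$. Since the disc is contractible, the parametrized isotopy extension theorem \cite{Ce}, \cite{Pa} extends these embeddings to a family of diffeomorphisms with support in a compact subset of $U$.
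\end{proof}

\begin{remark}
The number ten enters only here. We need one copy of $\BR^5$ for the domain of $F$ and one for its range.
\end{remark}

\section{Necklaces}\label{necklaces}

We now arrange beads around a circle. Fix a bead for $v_0$ and a bead for $v$.

\begin{notation}
Let $T=\BR/\BZ\times\BR^{n-1}$ with its flat metric, and let $T_1\subset T_2$ be the solid tori of radius $1$ and $2$ in $T$. Let $\mH=\Homeo(T_1\fix\partial)$ and let $\bar\mH$ be its closure in the space of self-maps of $T_1$. Extend each $f\in\bar\mH$ by the identity to $T$. It has a unique lift $\tilde f:\BR^n\to\BR^n$ that is the identity outside $\BR\times D^{n-1}$. This lift commutes with translation by $e$ and depends continuously on $f$.

Let $r\ge3$. Indices of beads are taken modulo $r+1$. Bead number $0$ is the bead for $v_0$, with parameter disc $D_0=D^3$. Beads $1,\dots,r$ are copies of the bead for $v$, with parameter discs $D_j=D^4$. Put $D=D_0\times\dots\times D_r$, so that $\partial D$ is a sphere of dimension $4r+2$. For a nonempty set $S$ of indices, the \emph{face} $F_S\subset\partial D$ is the set of $y$ with $y_j\in\partial D_j$ for all $j\in S$. We write $F_i$ for $F_{\{i\}}$.
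\end{notation}

\begin{definition}\label{placement}
A \emph{length vector} is an $\ell=(\ell_0,\dots,\ell_r)$ with $\ell_j\ge0$ and $\sum\ell_j=1$. Put $\theta_j=\ell_0+\dots+\ell_{j-1}$. Let $p_j$ be the function on $[0,4/3]$ that is affine on $[0,1/2]$ and on $[1/2,4/3]$ and satisfies
$$p_j(0)=0,\qquad p_j(1/2)=\ell_j/2,\qquad p_j(4/3)=\ell_j+\tfrac13\min(\ell_j,\ell_{j+1}).$$
If $\ell_j>0$, then $(\theta,u)\mapsto(\theta_j+p_j(\theta),\ell_ju)$ embeds $(0,4/3)\times\BR^{n-1}$ in $T$. Push bead number $j$ forward by this embedding and extend by the identity, to obtain $\psi^\ell_j(y_j)\in\mH$ for $y_j\in D_j$. If $\ell_j=0$, let $\psi_j^\ell(y_j)=\id$.
\end{definition}

\begin{lemma}\label{supports}
There is a $\rho\in(0,1)$, independent of $r$, such that the following hold.

i) The support of $\psi^\ell_j(y_j)$ has diameter at most $4\ell_j$ and lies in the slab $\theta_j<\theta<\theta_{j+1}+\ell_{j+1}/3$. In particular, beads whose indices are distinct and not cyclically adjacent have disjoint supports.

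ii) If $y_{j+1}\in\partial D_{j+1}$ and $\rho\le\ell_{j+1}/\ell_j\le1/\rho$, then $\psi^\ell_j(y_j)$ and $\psi^\ell_{j+1}(y_{j+1})$ have disjoint supports.
\end{lemma}

\begin{proof}
Part i) follows from the definition. By i), the two supports in ii) can meet only in $\theta_{j+1}<\theta<\theta_{j+1}+\ell_{j+1}/3$. After rescaling by $1/\ell_j$, their relative position there depends only on $\ell_{j+1}/\ell_j$, and it does so continuously. When this ratio is $1$ they are in the model position. The first support then lies in a fixed compact subset of $\inte A$, and the second is disjoint from $\inte A$ by Definition \ref{bead} b). They therefore remain disjoint for ratios near $1$.
\end{proof}

\begin{construction}\label{necklace}
Let $\ell^*$ be the length vector with equal entries, and abbreviate $\psi_j^{\ell^*}(y_j)$ to $\psi_j$. By Lemma \ref{supports}, nonadjacent $\psi_j$ commute, and
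\begin{equation}\label{commute}
\psi_i\text{ commutes with }\psi_{i-1}\text{ on the face }F_i.
\end{equation}
Define the \emph{necklace} $z_r:\partial D\to\mH$ by
$$z_r=\psi_{i-1}\cdots\psi_0\,\psi_r\cdots\psi_{i+1}\psi_i\quad\text{on }F_i.$$
Thus we apply all the beads in cyclic order, starting with number $i$. On $F_S$, cut the cyclic word just before each index in $S$. For $i\in S$ let $i'$ be the next element of $S$ in cyclic order. The resulting blocks commute with each other by \eqref{commute}, so each of the formulas for $z_r$ that apply on $F_S$ gives
\begin{equation}\label{blocks}
z_r=\prod_{i\in S}(\psi_{i'-1}\cdots\psi_{i+1}\psi_i)=\prod_{i\in S}(\psi_{i'-1}\cdots\psi_{i+1})\cdot\prod_{i\in S}\psi_i .
\end{equation}
Hence $z_r$ is well defined and continuous. Each bead is supported in a ball, so by the Alexander trick $z_r$ takes values in the identity component of $\mH$.
\end{construction}

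\section{Reversed Pairs on Circles in $S^1\times\BR^{n-1}$}\label{invariant}

In this section we show that necklaces are essential. The invariant counts pairs of points on a line $\BR\times\{u\}$ whose images again lie on such a line, but in the opposite order. We only use pairs at distance between $1$ and $2$. This is what will allow us to apply the invariant to maps that are not injective.

\begin{convention}
Framed means stably framed, and $\Ofr_*$ denotes framed bordism, so that $\Ofr_*(\mathrm{pt})=\pi_*^s$. Codimension zero submanifolds of Euclidean space and their boundaries have their standard framings. Solution sets of continuous equations are taken after a small smooth perturbation to transversality, and they carry the induced framings.
\end{convention}

\begin{definition}\label{W}
Let $\mU$ be the set of continuous maps $V:T_2\times[1,2]\to\BR^n\setminus\{0\}$ such that $\theta\circ V>0$ on the boundary of $T_2\times[1,2]$. It is an open subset of a Banach space. Define a continuous map $\lambda:\mH\to\mU$ by
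$$\lambda(h)(x,s)=\tilde h(x+se)-\tilde h(x).$$
This is independent of the lift of $x$ to $\BR^n$. It is nonzero since $\tilde h$ is injective, and it equals $se$ on the boundary.

Let $\Delta\subset T_2$ be a meridian disc. If $B$ is a closed framed $m$-manifold and $\Phi:B\to\mU$ is continuous, then
$$\{(b,x,s)\in B\times\Delta\times[1,2]:\ \Phi(b)(x,s)\in\BR_{<0}\,e\}$$
is a closed framed $(m+1)$-manifold. Denote its class by $W(\Phi)$. This defines a homomorphism
$$W:\Ofr_m(\mU)\to\pi^s_{m+1}.$$
In computing $W$ we may replace $\Delta$ by any framed manifold that is bordant to it in $(T_2,\partial T_2)$.
\end{definition}

\begin{theorem}\label{value}
$W(\lambda\circ z_r)=\pm\alpha_{r+1}$.
\end{theorem}

\begin{proof}
We unwrap the necklace in the universal cover and identify $W$ with the fixed point index of a trip once around it.

\vskip 8pt
\noindent\emph{Step 1: A simpler representative.} For $y\in D$ put
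$$\Psi_i=\psi_i\cdots\psi_1,\qquad G=\Psi_{r-1}\psi_0\Psi_{r-1}^{-1},$$
with $\Psi_0=\id$. These are defined on all of $D$ and have values in the identity component. So $z_r$ is homotopic to $z'=G^{-1}z_r\Psi_r^{-1}$. On $F_0$ we have $z_r=\Psi_r\psi_0$, and hence
$$z'=G^{-1}\Psi_r\psi_0\Psi_r^{-1}=G^{-1}\psi_rG\psi_r^{-1}.$$
On $F_i$ with $i\ge1$, \eqref{commute} gives $\Psi_r=\Psi_{i-1}(\psi_r\cdots\psi_i)$, so $z_r\Psi_r^{-1}=\Psi_{i-1}\psi_0\Psi_{i-1}^{-1}$. In the same way $\Psi_{r-1}=\Psi_{i-1}(\psi_{r-1}\cdots\psi_i)$, and the word in parentheses commutes with $\psi_0$. Therefore
\begin{equation}\label{G}
G=\Psi_{i-1}\psi_0\Psi_{i-1}^{-1}\quad\text{on }F_i,\ i\ge1,
\end{equation}
and $z'=\id$ on these faces.

\vskip 8pt
\noindent\emph{Step 2: Unwrapping.} For $j\in\BZ$ put $A_j=(A+je)/(r+1)$ and $L_j=(L+je)/(r+1)$. Then
$$A_{j-1}\subset\inte L_j\subset A_j,\qquad A_r=A_{-1}+e.$$
For the rest of the proof $\psi_j$, $0\le j\le r$, denotes the single copy of the $j$-th bead in $\BR^n$ that is supported in $(U+je)/(r+1)$. Define $\Psi_i$ and $G$ by the same words as before. The homeomorphism $\psi_j$ is supported in $\inte A_j$ and is the identity on $A_{j-2}$. On $F_j$ it is also the identity on $A_{j-1}$. For $y\in D$ let
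$$w=G^{-1}\psi_rG\psi_r^{-1}\in\Homeo(\BR^n).$$
Now $\psi_r$ commutes with $\psi_0,\dots,\psi_{r-2}$, and on $F_r$ it commutes with $\psi_{r-1}$ as well. Since \eqref{G} still holds, $w=\id$ on $F_i$ for every $i\ge1$.

On $F_0$, all the $\psi_j$ are the identity outside $R=\inte A_r\setminus\inte A_{-1}$. The translates of $R$ by multiples of $e$ partition $\BR^n$. So on $F_0$ the lift $\tilde z'$ preserves each of these translates and agrees with $w$ on $R$.

Let $Y$ be the part of $\partial A_{-1}$ at distance at most $2$ from the $\theta$-axis. Together with a flat disc to its left it bounds a region in this cylinder, so its projection to $T_2$ is framed bordant to $\Delta$. On $D\times Y\times[1,2]$ consider the nowhere zero function
$$V(y,x,s)=w(x+se)-w(x).$$
The set $V^{-1}(\BR_{<0}\,e)$ is a compact framed manifold, and we determine its boundary.

i) For $x\in\partial Y$ we have $V=se$, so there is no contribution.

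ii) For $s=2$, the point $x+2e$ is fixed by $w$ and lies to the right of all of $A_r$, while $w(x)\in A_r$. Again there is no contribution.

iii) For $y\in\partial D$ we claim that $V$ and $\lambda(z')$ agree wherever either has negative first coordinate. On $F_i$ with $i\ge1$ both equal $se$. On $F_0$ the point $x$ is fixed by $w$ and by $\tilde z'$. If $x+se\in R$, the two maps agree at $x+se$. If not, then $x+se$ and both of its images lie outside $\inte A_r$, and hence to the right of $x$. This proves the claim. So this part of the boundary represents $\pm W(\lambda\circ z_r)$.

iv) For $s=1$, the point $x+e\in\partial A_r$ is fixed by $w$. Since $\Psi_r$ fixes $x$, we have $w(x)=G^{-1}\Theta(x)$, where $\Theta=\psi_r\cdots\psi_1\psi_0$. The map $G$ is supported in $L_r$, and no point of $L_r$ lies to the right of $x+e$. So $V$ and $x+e-\Theta(x)$ agree wherever either has negative first coordinate.

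Write $f_y(x)=\Theta(x)-e$. We conclude that $\pm W(\lambda\circ z_r)$ is represented by
$$N=\{(y,x)\in D\times Y:\ x-f_y(x)\in\BR_{<0}\,e\}.$$

\vskip 8pt
\noindent\emph{Step 3: Fixed points.} The map $f_y$ sends $A_{-1}$ into its own interior, and $f_y(x)=x-e$ on $L_{-1}$. If $y\in F_i$, then $\psi_{i-1}\cdots\psi_0$ sends $A_{-1}$ into $A_{i-1}$, and the remaining factors of $\Theta$ are the identity there. Since $A_{i-1}\subset\inte L_r$, it follows that $f_y(A_{-1})\subset\inte L_{-1}$ for $y\in\partial D$. Therefore
$$\{(y,x)\in D\times A_{-1}:\ x-f_y(x)\in\BR_{\le0}\,e\}$$
has no points with $x\in L_{-1}$ or with $y\in\partial D$. It is a compact framed cobordism between $N$ and $\Fix(f)=\{(y,x):f_y(x)=x\}$.

\vskip 8pt
\noindent\emph{Step 4: The index.} Let $K$ be the closure of $A_{-1}\setminus L_{-1}$ and let $K_0=K\cap L_{-1}$. Then $f$ is a map of pairs
$$(D\times K,\ \partial D\times K\cup D\times K_0)\to(\inte A_{-1},\inte L_{-1}).$$
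The fixed set of any such map, or of a homotopy of such maps, is compact and stays in the interior of $D\times K$. So its class depends only on the induced homotopy class $\Sigma^{4r+3}P\to P$. By Definition \ref{bead} c) this class is
$$v^r\circ\Sigma^{4r}v_0=\varphi\circ\Sigma^{4r+3}\pi,\qquad\text{where }\varphi=v^{r+1}\circ\Sigma^{4r+4}\iota.$$
We may therefore assume that $f_y(x)=\varphi_y(\pi(x))$. Here $\pi:A_{-1}\to S^3=\BR^3\cup\{\infty\}$ equals $\infty$ near $L_{-1}$. The map $\varphi:D\times S^3\to\inte A_{-1}$ is constant near $\partial D\times S^3\cup D\times\{\infty\}$, with value in $\inte L_{-1}$.

We finish with the commutativity argument for the fixed point index \cite{Do}. For $t\in[0,1]$ consider the equations
$$x=\varphi_y(a),\qquad\pi(x)=ta$$
in $y\in\inte D$, $a\in\BR^3$ and $x\in\inte A_{-1}\cap\pi^{-1}(\BR^3)$. At a solution $\pi\varphi_y(a)\ne\infty$, which confines $(y,a)$ to a compact subset of $\inte D\times\BR^3$. So the solutions form a compact framed cobordism. At $t=1$, eliminating $a$ gives $\Fix(f)$. At $t=0$, eliminating $x$ gives $(\pi\varphi)^{-1}(0)$. The latter represents $\pi\circ\varphi=\alpha_{r+1}$.
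\end{proof}

\begin{remark}
The necklaces consist of diffeomorphisms. Thus for $n\ge10$ and every $r\ge3$, some $(4r+2)$-sphere of diffeomorphisms of $S^1\times D^{n-1}$ fixing the boundary is essential in $\mH$.
\end{remark}

\section{Sorting a Necklace}\label{sorting}

In this section we deform all the necklaces into a single compact subset of $\bar\mH$. We then show that continuous functions on this subset do not detect long necklaces.

\begin{definition}\label{sorted}
Write $y\in\partial D$ as $y_j=t_jx_j$ with $t_j\in[0,1]$ and $x_j\in\partial D_j$. Let $\ell=\ell(y)$ be the length vector proportional to $(t_0,\dots,t_r)$. The coordinates $(\ell,x)$ identify $\partial D$ with the join of the spheres $\partial D_j$. The \emph{sorted necklace} $\zeta_r(y)\in\mH$ is the product of the homeomorphisms $\psi_j^\ell(x_j)$, ordered so that a longer bead always acts before a shorter one. For $\eta>0$, let $\zeta_r^{\eta}(y)$ be the product, in the same order, of those with $\ell_j\ge\eta$.
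\end{definition}

Every $x_j$ is a boundary parameter. So by Lemma \ref{supports} beads of equal length commute, and $\zeta_r$ is well defined. It is also continuous. Indeed, near a given $y$ the order can change only among beads that have equal lengths at $y$. If that length is positive they still commute nearby, and if it is zero they are close to the identity.

\begin{proposition}\label{homotopic}
The maps $\zeta_r,z_r:\partial D\to\mH$ are homotopic.
\end{proposition}

\begin{proof}
For $(y,t)\in F_S\times[0,1]$ consider the length vector $\ell=(1-t)\ell(y)+t\ell^*$. The indices in $S$ all have the same length, which is maximal and so positive. To each maximal cyclic interval $\{a,\dots,b\}$ of indices outside $S$ associate the slab
$$[\theta_a,\ \theta_{b+1}+\ell_{b+1}/3]\times D^{n-1}.$$
These slabs are disjoint $n$-balls in $T_1$. Let $\mH_S(y,t)\subset\mH$ be the group of homeomorphisms that are the identity outside their interiors. Rescaling the slabs identifies it, continuously in $(y,t)$, with a fixed product of copies of $\Homeo(D^n\fix\partial)$. This product is contractible by the Alexander trick. Define the coset
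$$C_S(y,t)=\mH_S(y,t)\cdot\prod_{j\in S}\psi_j^\ell(y_j).$$
The factors of the product commute. Suppose that $S\subset S'$ and $y\in F_{S'}$. Then the slabs for $S'$, and the supports of the beads indexed by $S'\setminus S$, lie in the slabs for $S$. Hence $C_{S'}(y,t)\subset C_S(y,t)$.

For $y\in F_S$ we have $\zeta_r(y)\in C_S(y,0)$, since the beads indexed by $S$ may be taken to act first. By \eqref{blocks} we have $z_r(y)\in C_S(y,1)$. The boundary of $F_S$ is the union of the $F_{S'}$ with $S'\supsetneq S$. By downward induction on $|S|$, contractibility now lets us extend these two maps over each $F_S\times[0,1]$, with value in $C_S(y,t)$ at $(y,t)$.
\end{proof}

\begin{lemma}\label{small beads}
There is a constant $c$, independent of $r$, such that $d(\zeta_r(y),\zeta^\eta_r(y))\le c\eta$ for all $y$ and $\eta$.
\end{lemma}

\begin{proof}
We obtain $\zeta_r(y)$ from $\zeta_r^\eta(y)$ by then applying the beads of length less than $\eta$. Follow a point as these are applied, and list the beads that move it. Two consecutive beads of the list have intersecting supports. By Lemma \ref{supports}, the length of the second is less than $\rho$ times the length of the first. The point therefore moves a total distance of at most $4\eta(1+\rho+\rho^2+\cdots)$.
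\end{proof}

\begin{proposition}\label{compact}
The closure $\mC$ of $\bigcup_{r\ge3}\zeta_r(\partial D)$ in $\bar\mH$ is compact.
\end{proposition}

\begin{proof}
A single homeomorphism $\psi^\ell_j(x_j)$ is determined by which of the two model beads is used and by $x_j$, $\theta_j$, $\ell_j$ and $\min(1,\ell_{j+1}/\ell_j)$. It depends continuously on these data and tends to the identity as $\ell_j\to0$. So all such homeomorphisms, for all $r$, lie in one compact set $\mathcal K\subset\mH$ containing the identity. Each $\zeta_r^\eta(y)$ is a product of at most $1/\eta$ elements of $\mathcal K$, and these products form a compact set. By Lemma \ref{small beads}, the union in the statement is totally bounded. Finally, $\bar\mH$ is complete.
\end{proof}

\begin{proposition}\label{vanishing}
Let $\Lambda:\mC\to\mU$ be continuous. Then for all sufficiently large $r$, the order of $W(\Lambda\circ\zeta_r)$ is a power of two.
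\end{proposition}

\begin{proof}
Since $\Lambda(\mC)$ is compact and $\mU$ is open, there is a $\delta>0$ such that $\mU$ contains the $\delta$-ball about each point of $\Lambda(\mC)$. Choose $\eta>0$ so that $\|\Lambda(f)-\Lambda(f')\|<\delta$ whenever $d(f,f')\le2c\eta$. Let $r+1>2/\eta$.

Choose a base point $*$ in each $\partial D_j$, and a continuous $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\eta/2]$ and to $0$ on $[\eta,\infty)$. For a set $J$ of indices let $x^J$ be obtained from $x$ by replacing $x_j$ with $*$ for all $j\in J$. Define the convex combination
$$\Phi(\ell,x)=\sum_J\ \prod_{j\in J}\chi(\ell_j)\prod_{j\notin J}(1-\chi(\ell_j))\ \Lambda\zeta_r(\ell,x^J).$$
In a term with nonzero coefficient, only beads of length less than $\eta$ have been changed. By Lemma \ref{small beads}, $\Phi$ is within $\delta$ of $\Lambda\zeta_r$, so the two are homotopic as maps to $\mU$.

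The value $\Phi(\ell,x)$ is independent of $x_j$ when $\ell_j\le\eta/2$. So $\Phi$ factors through the quotient $Z$ of $\partial D$ in which the coordinate $x_j$ is forgotten wherever $\ell_j\le\eta/2$. It suffices to show that the class of $\partial D\to Z$ vanishes in $\Ofr_*(Z)\otimes\BZ[\frac12]$.

Let $\mu_j$ be a reflection of $D_j$. The $\mu_j$ generate an action of $(\BZ/2)^{r+1}$ on $\partial D$ and on $Z$. For a space $X$ with such an action, let $E_*(X)$ be the part of $\Ofr_*(X)\otimes\BZ[\frac12]$ on which every $\mu_j$ acts by $-1$. This is a natural direct summand, so it has Mayer--Vietoris sequences for invariant open covers. The invariant open sets $Z_j=\{\ell_j<\eta/2\}$ cover $Z$, because $r+1>2/\eta$. Since $\mu_j$ is the identity on $Z_j$, the functor $E_*$ vanishes on every invariant open subset of $Z_j$. By induction on the number of sets, $E_*(Z)=0$. On the other hand, the fundamental class of the sphere $\partial D$ with its bounding framing is reversed by each $\mu_j$. It lies in $E_*(\partial D)$, and so it maps to zero.
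\end{proof}

\section{Approximate Inverses}\label{inverses}

\begin{theorem}\label{main}
Let $M$ be a nonempty compact manifold of dimension at least ten, or a nonempty compact Hilbert cube manifold. There are a compact set $C\subset\bar H(M)$ and an $\epsilon>0$ such that $C$ has no $\epsilon$-inverse.
\end{theorem}

\begin{proof}
The space $M$ has an open subset homeomorphic to $\BR^n\times I$, where $n\ge10$ and $I$ is either a point or the Hilbert cube. Since $T$ embeds in $\BR^n$ as an open set, we may regard $T\times I$ as an open subset of $M$. For $f\in\mC$, extend $f\times\id$ by the identity to a self-map $f_M$ of $M$. These maps form a compact set $C\subset\bar H(M)$.

Suppose that $g$ is an $\epsilon$-inverse for $C$, and fix $p\in I$. Take $\epsilon$ so small that for $x\in T_2$, every point of $M$ within $\epsilon$ of $(x,p)$ lies in $T\times I$ and has $T$-coordinate within $1/4$ of $x$. Since $f_M$ is the identity outside $T\times I$, the point $g(f_M,(x,p))$ also lies in $T\times I$. Call its $T$-coordinate $g_f(x)$. Then $d(fg_f(x),x)<1/4$. There is a unique lift $\tilde g_f$ of $g_f$ to universal covers with
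\begin{equation}\label{quarter}
|\tilde f\tilde g_f(x)-x|<1/4.
\end{equation}
It commutes with translation by $e$ and depends continuously on $f$. Define
$$\Lambda(f)(x,s)=\tilde g_f(x+se)-\tilde g_f(x).$$

We check that $\Lambda(f)\in\mU$. By \eqref{quarter}, the images of $\tilde g_f(x+se)$ and $\tilde g_f(x)$ under $\tilde f$ are more than $1/2$ apart, so $\Lambda(f)$ is nowhere zero. For $s=1$ and $s=2$ it equals $se$. If $x$ lies over $\partial T_2$, then $fg_f(x)\notin T_1$. Since $f$ maps $T_1$ to itself and is the identity elsewhere, this gives $\tilde g_f(x)=\tilde f\tilde g_f(x)$. The same holds for $x+se$, so the first coordinate of $\Lambda(f)(x,s)$ exceeds $s-1/2$. Thus $\Lambda:\mC\to\mU$ is a continuous map.

If $f$ is a homeomorphism, then the maps
$$x\longmapsto\tilde f^{-1}\big((1-t)x+t\tilde f\tilde g_f(x)\big),\qquad t\in[0,1],$$
join $\tilde f^{-1}$ to $\tilde g_f$. They commute with translation by $e$, satisfy \eqref{quarter}, and depend continuously on $f\in\mC\cap\mH$. Hence $\Lambda\circ\zeta_r$ is homotopic in $\mU$ to the map $y\mapsto\lambda(\zeta_r(y)^{-1})$. Inversion acts by $-1$ on the homotopy groups of the identity component of $\mH$. So Proposition \ref{homotopic} and Theorem \ref{value} give
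$$W(\Lambda\circ\zeta_r)=\pm\alpha_{r+1}\qquad\text{for all } r\ge3.$$
By Lemma \ref{alpha} this element has order three, contrary to Proposition \ref{vanishing}.
\end{proof}

\begin{corollary}\label{no approximation}
Let $M$, $C$ and $\epsilon$ be as in Theorem \ref{main}. There is no continuous $h:C\to H(M)$ with $d(h(f),f)<\epsilon$ for all $f\in C$. In particular, $\bar H(M)$ is not continuously approximable.
\end{corollary}

\begin{proof}
Otherwise $g(f,x)=h(f)^{-1}(x)$ would be an $\epsilon$-inverse for $C$.
\end{proof}

\section{Further Applications}\label{applications}

Our first application says that the property of being a near-homeomorphism cannot be checked one slice at a time.

\begin{corollary}
Let $M$ and $C$ be as in Theorem \ref{main}. The self-map $F(f,x)=(f,f(x))$ of the compact metric space $C\times M$ restricts to a near-homeomorphism of every slice $\{f\}\times M$. It is not a uniform limit of homeomorphisms of $C\times M$, even if these are not required to preserve slices.
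\end{corollary}

\begin{proof}
Give $C\times M$ the maximum metric. Suppose that a homeomorphism $F'$ is within $\epsilon/2$ of $F$, and write $F'^{-1}(f,x)=(f',x')$. Then $d(f',f)<\epsilon/2$ and $d(f'(x'),x)<\epsilon/2$. So $g(f,x)=x'$ is an $\epsilon$-inverse for $C$.
\end{proof}

For the solid torus, the obstruction remains when we ask for no metric control at all.

\begin{corollary}
For $n\ge10$, the inclusion of $\Homeo(S^1\times D^{n-1}\fix\partial)$ in its closure is not a homotopy equivalence.
\end{corollary}

\begin{proof}
Suppose that $h:\bar\mH\to\mH$ is continuous and that its restriction to $\mH$ is homotopic to the identity. Then $\Lambda=\lambda\circ h$ satisfies $W(\Lambda\circ\zeta_r)=\pm\alpha_{r+1}$ for all $r\ge3$, contrary to Proposition \ref{vanishing}.
\end{proof}

\section{Questions}\label{questions}

\begin{question}
Is $\bar H(M)$ continuously approximable when $3\le\dim M\le9$?
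\end{question}

The argument of \S\S\ref{necklaces}--\ref{inverses} applies in any dimension in which $v$ and $v_0$ have beads. Since $P$ embeds up to homotopy in $\BR^5$, the following is a question about spaces of embeddings.

\begin{question}
What is the least $n$ for which the Adams map is realized by a bead in $\BR^n$?
\end{question}

\begin{question}
Let $M$ be a finite-dimensional compact manifold, and suppose that a compact set $C\subset\bar H(M)$ has an $\epsilon$-inverse for every $\epsilon>0$. Is $C$ continuously approximable?
\end{question}

\end{document}
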